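\documentclass{article}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}

\title{Optimal Canonical Degree Bounds for Singular Divisors via Symmetric Powers of Higgs Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
Let \(X\) be a smooth complex projective threefold with ample canonical class and \(K_X^3\ge 54\chi(\omega_X)\). We prove that for every \(\varepsilon>0\) there is a constant \(B\) such that every irreducible surface \(D\subset X\), with arbitrary singularities and resolution \(\widetilde D\), satisfies
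\[
   K_X^2\cdot D\le\Bigl(\frac32+\varepsilon\Bigr)K_{\widetilde D}\cdot K_X+B.
\]
Compact orthogonal Shimura threefolds show that \(3/2\) is optimal. In dimension two the same argument proves the conjectured bound \(K_X\cdot C\le(4+\varepsilon)(g-1)+B\) on every surface of general type with non-negative signature. In every dimension \(n\) it gives a bound with coefficient \(n+1+\varepsilon\) when \(K_X\) is ample and \(\Omega^1_X\) is nef.
\end{abstract}

\noindent\textbf{2020 Mathematics Subject Classification.}
Primary 14J30; Secondary 14J29, 14J60, 14G35, 32Q45.

\medskip
\noindent\textbf{Keywords.}
Canonical degree, Higgs bundles, Bogomolov--Gieseker inequality, Vojta's conjecture, Shimura varieties.

\section{Introduction}

\subsection{The degree bounds}

Miyaoka \cite{Miy} proved that on a minimal surface of general type with \(K_X^2>c_2(X)\), the canonical degree of a curve is bounded linearly by its geometric genus \(g\). The best coefficient is predicted by a conjecture which Ciliberto and Roulleau \cite[Conjecture~5.2]{CR} attribute to Vojta:
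\begin{equation}\label{eq:conj}
   K_X\cdot C\le(4+\varepsilon)(g-1)+B(X,\varepsilon).
\end{equation}
Shimura curves on quotients of the bidisk show that \(4\) cannot be lowered \cite{ACG}. Lu and Miyaoka \cite{LM97} took up the corresponding problem for divisors in higher dimension. We determine the best coefficient, for divisors with arbitrary singularities, on the class of surfaces and threefolds whose Chern ratio lies between that of a ball quotient and that of a quadric.

Let \(X\) be a smooth complex projective variety of general type, of dimension \(n\ge2\), with \(K_X^n>0\). For a prime divisor \(D\) with a resolution \(\rho:\widetilde D\to D\subset X\), put
\[
   d(D)=K_X^{n-1}\cdot D,\qquad
   k(D)=K_{\widetilde D}\cdot(\rho^*K_X)^{n-2},\qquad
   c(X)=\frac{c_2(X)\cdot K_X^{n-2}}{K_X^n}.
\]
The number \(k(D)\) does not depend on the resolution. For \(n=2\) it equals \(2g-2\).

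If \(k(D)\) is small compared with \(d(D)\), then the conormal line of \(D\) is very positive. We exploit this as follows. We take a high symmetric power of Simpson's uniformizing Higgs bundle \(\Omega^1_X\oplus\cO_X\) and modify it along an \(N\)-th root of \(D\). The modification affects only one line, the top power of the conormal line, and \(N\) is comparable to \(d(D)\). A destabilizing subsheaf would give an algebraic equation of bounded degree for the conormal directions of \(D\). Once all such equations are taken into account, the modified sheaf is semistable, and the Bogomolov--Gieseker inequality gives the bound.

\begin{theorem}\label{thm:three}
Let \(X\) be a smooth projective threefold with \(K_X\) ample and \(K_X^3\ge54\chi(\omega_X)\). For every \(\varepsilon>0\) there is a constant \(B\) such that every prime divisor \(D\subset X\) satisfies
\[
   d(D)\le\Bigl(\frac32+\varepsilon\Bigr)k(D)+B.
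\]
\end{theorem}

For comparison, Yau's inequality reads \(K_X^3\le64\chi(\omega_X)\). The two-dimensional statement needs neither ampleness nor minimality.

\begin{theorem}\label{thm:two}
Inequality \eqref{eq:conj} holds for all integral curves on every smooth projective surface of general type with \(K_X^2\ge2c_2(X)\).
\end{theorem}

Under a positivity assumption we obtain a coefficient which depends only on the dimension.

\begin{theorem}\label{thm:nef}
Let \(X\) be smooth and projective of dimension \(n\ge2\), with \(K_X\) ample and \(\Omega^1_X\) nef. For every \(\varepsilon>0\) there is a constant \(B\) such that every prime divisor satisfies \(d(D)\le(n+1+\varepsilon)k(D)+B\).
\end{theorem}

\subsection{Arbitrary Chern ratio and sharpness}

Theorems~\ref{thm:three} and~\ref{thm:two} are special cases of a bound valid for every Chern ratio. Put
\[
   \lambda_2(c)=\frac13+\sqrt{\frac{c-1/3}{6}},\qquad
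   \lambda_3(c)=\max\left\{\frac14+\sqrt{\frac{c-3/8}{10}},\ \frac29+\sqrt{\frac{c-10/27}{6}}\right\}.
\]

\begin{proposition}\label{prop:general}
Let \(X\) be a smooth surface of general type with \(K_X^2>0\), or a smooth threefold with \(K_X\) ample. For every \(\lambda>\lambda_n(c(X))\) there is a constant \(B\) such that every prime divisor satisfies
\[
   (1-\lambda)\,d(D)\le k(D)+B.
\]
\end{proposition}

The square roots are real by the Miyaoka--Yau inequality. One has \(\lambda_2(c)<1\) for \(c<3\), and \(\lambda_3(c)<1\) for \(c<4\). This covers all smooth hypersurfaces of degree at least \(8\) in \(\PP^3\) and \(\PP^4\).

\begin{proposition}\label{prop:sharp}
For every \(n\ge2\) there is a smooth projective \(X\) of dimension \(n\), with \(K_X\) ample and \(c(X)=(n^2-n+2)/(2n^2)\), which contains prime divisors of unbounded degree satisfying
\[
   d(D)=\frac{n}{n-1}\,k(D).
\]
In particular, the coefficients \(3/2\) in Theorem~\ref{thm:three} and \(4\) in Theorem~\ref{thm:two} cannot be lowered.
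\end{proposition}

\begin{remark}\label{rem:earlier}
The closest earlier result is Miyaoka's orbibundle inequality \cite[Theorem~1.3]{Miy}. It gives Proposition~\ref{prop:general} for surfaces with the square root doubled, and hence \eqref{eq:conj} when \(K_X^2\ge\frac83c_2(X)\). Inequality \eqref{eq:conj} was also known for bidisk quotients \cite{ACG}. The idea of giving a curve a weight inversely proportional to its degree, and of realizing this weight on a branched cover, is Miyaoka's. Treating separately the curves that are tangent to a web goes back to Bogomolov \cite{Bog77}; see \cite{XZ} for bounds in families of foliations.

Proofs of Vojta's conjecture for points of bounded degree and of the geometric Lang conjecture have recently been announced \cite{OAI}. For their use on surfaces, and a sharp inequality for curves of genus at most one, see \cite{GHX1,GHX2}. These works require no hypothesis on Chern numbers. As far as we know they do not determine the coefficient of \(k(D)\), and we do not use them.

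We do not prove \eqref{eq:conj} for surfaces of negative signature, nor an optimal bound in dimension \(n\ge4\). Our constants \(B\) are not explicit.
\end{remark}

\section{Higgs Sheaves and Root Covers}

\subsection{Notation and standard results}

Surfaces are smooth and projective over \(\C\) unless stated otherwise. A Higgs sheaf is a coherent sheaf \(G\) with an \(\cO\)-linear map \(\theta:G\to G\otimes\Omega^1\) such that \(\theta\wedge\theta=0\). Stability means slope stability, tested on \(\theta\)-invariant subsheaves. For a real divisor \(\Theta\) on a surface we use the additive invariant
\[
   \ch_2^\Theta(G)=\ch_2(G)+\Theta\cdot c_1(G)+\tfrac12\rk(G)\,\Theta^2 .
\]
We quote the following results.

\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R:Simpson} Let \(G\) be a Higgs bundle of rank \(r\) on a surface, stable for an ample class. Then \(\ch_2(G)\le c_1(G)^2/(2r)\). Moreover \(G\) has a Hermitian--Yang--Mills metric, so the symmetric powers of \(G\) and \(G^\vee\) are semistable \cite[Theorem~1, Propositions~3.3 and~3.4]{Sim}.
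\item\label{R:Bog} A line bundle on a surface \(Y\) with a non-zero map to \(\Omega^1_Y\) is not big \cite{Bog78}.
\item\label{R:stable} If \(X\) is smooth and projective with \(K_X\) nef and big, then \(\Omega^1_X\) is \(K_X\)-semistable \cite{Tsu,Eno}. If \(K_X\) is ample, it remains semistable on a general complete intersection surface cut out by members of \(|aK_X|\), for \(a\) large and divisible \cite[Theorem~7.1.1]{HL}.
\item\label{R:Groth} On a polarized variety, the torsion-free quotients of a fixed vector bundle with degree bounded above form a bounded family \cite[Lemma~1.7.9]{HL}.
\end{enumerate}

\begin{lemma}\label{lem:BG}
Let \(M\) be a nef and big integral divisor on a surface \(Y\).
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If \(A\) is ample, an \(M\)-stable Higgs bundle is \((M+\varepsilon A)\)-stable for all small \(\varepsilon>0\).
\item If \(G\) is a torsion-free \(M\)-semistable Higgs sheaf and \((c_1(G)+\rk(G)\Theta)\cdot M=0\), then \(\ch_2^\Theta(G)\le0\).
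\end{enumerate}
\end{lemma}

\begin{proof}
Let the stable bundle have rank \(r\). The \(M\)-slope of a Higgs subsheaf of smaller rank is smaller by at least \(1/r^2\), while its \(A\)-slope is bounded above. This proves (1).

For (2), a Jordan--H\"older filtration reduces us to the stable case. Passing to the double dual preserves \(c_1\) and does not decrease \(\ch_2\), so we may assume that \(G\) is locally free, of rank \(r\). By (1) and \ref{R:Simpson},
\[
   \ch_2^\Theta(G)\le\frac{(c_1(G)+r\Theta)^2}{2r}.
\]
The right-hand side is non-positive by the Hodge index theorem.
\end{proof}

If \(\pi:Y\to S\) is a generically finite morphism of surfaces, a divisor \(Z\) contracted by \(\pi\) is orthogonal to all classes pulled back from \(S\). Hence \(Z^2\le0\). We use this repeatedly.

\begin{lemma}\label{lem:torsion}
Let \(\pi:Y\to S\) be as above, and let \(U\) be torsion-free on \(S\). Then \(\ch(\pi^*U)=\pi^*\ch(U)\). Every coherent torsion subsheaf \(\mathcal T\subset\pi^*U\) is supported over a finite subset of \(S\) and satisfies \(\ch_2(\mathcal T)\le0\).
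\end{lemma}

\begin{proof}
Choose a locally free resolution \(0\to F_1\to F_0\to U\to0\). The map \(\pi^*F_1\to\pi^*F_0\) is generically injective, hence injective. This gives the first assertion.

The sheaf \(\mathcal T\) is supported over the finite set \(\Sigma\) where \(U\) is not locally free. Write \(\mathcal T=F'/\pi^*F_1\) with \(F'\subset\pi^*F_0\). Trivialize \(F_1\) near \(\Sigma\). Since \(F'\) is torsion-free, this embeds \(\mathcal T\) in a direct sum of copies of \(\mathcal K_Y/\cO_Y\), where \(\mathcal K_Y\) is the sheaf of rational functions. Thus \(\mathcal T\) is filtered by coherent subsheaves of \(\mathcal K_Y/\cO_Y\). Each of them has the form \(\mathcal J(Z)/\cO_Y\), with \(Z\) contracted and \(\mathcal J\) an ideal of finite colength \(l\). Its second Chern character is \(Z^2/2-l\le0\).
\end{proof}

\subsection{Splitting a singular curve}

Let \(S\) be a surface with a very ample divisor \(A\). For an integral curve \(C\subset S\) put
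\[
   \kappa(C)=(K_S+2A)\cdot C .
\]

\begin{lemma}\label{lem:split}
There is a generically finite morphism of surfaces \(\rho:S'\to S\), of some degree \(\delta\), such that \(\rho^*C=\sigma_1+\dots+\sigma_e\) is a sum of distinct smooth irreducible curves dominating \(C\), and
\[
   \sum_j\sigma_j^2=-\delta\,\kappa(C).
\]
\end{lemma}

\begin{proof}
A general pencil in \(|A|\) has no base point on \(C\). None of its members is singular at a point of \(C\), because such members form a subset of codimension at least two in \(|A|\). Blowing up the base points gives a fibration \(x:S_1\to\PP^1\) which is smooth along \(C\) and finite on \(C\).

Let \(C^+\) be the smooth curve whose function field is the Galois closure of \(\C(C)/\C(x)\). The product \(S_1\times_{\PP^1}C^+\) is integral, and it is smooth over \(C^+\) near the inverse image of \(C\). Let \(S'\) be a resolution which is an isomorphism there. The inverse image of \(C\) is a Cartier divisor, finite over \(C^+\), whose generic fibre consists of reduced rational points. It is therefore a sum of distinct sections \(\sigma_j\). The normal bundle of \(\sigma_j\) is the pull-back of the relative tangent bundle of \(x\), and the latter has degree \(-\kappa(C)\) on \(C\).
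\end{proof}

\begin{definition}\label{def:root}
Let \(N\ge2\). An \emph{\(N\)-th root cover} of \((S',\{\sigma_j\})\) is a generically finite morphism of surfaces \(Y\to S'\) such that \(\C(Y)/\C(S)\) is Galois and each \(\sigma_j\) pulls back to \(NR_j\) for an effective divisor \(R_j\). We write \(\pi:Y\to S\) for the composite.
\end{definition}

Such covers exist. Cover \(S'\) by finitely many open sets on which the \(\sigma_j\) are principal, adjoin \(N\)-th roots of their equations, take the Galois closure over \(\C(S)\), and choose a smooth model dominating \(S'\). If \(y\) and \(z\) are local equations of \(\sigma_j\) and \(R_j\), then \(y\) is a unit times \(z^N\). Hence
\begin{equation}\label{eq:dy}
   dy\in z^{N-1}\Omega^1_Y .
\end{equation}

\section{Two Inequalities for a Singular Curve}

In this section \(C\subset S\) is an integral curve, \(f:\widetilde C\to S\) is its normalization, and \(df:f^*\Omega^1_S\to\Omega^1_{\widetilde C}\) is the restriction of one-forms.

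\subsection{Modification of a Higgs sheaf}

Let \((U,\theta)\) be a torsion-free Higgs sheaf on \(S\). Let \(q:f^*U\to L\) be a surjection onto a line bundle such that
\begin{equation}\label{eq:tangent}
   (q\otimes df)\circ f^*\theta=0 .
\end{equation}
For a torsion-free Higgs quotient \(Q\) of \(U\), put \(\epsilon(Q)=1\) if \(q\) factors through \(f^*Q\) at the generic point of \(\widetilde C\), and \(\epsilon(Q)=0\) otherwise. The next statement is a Bogomolov--Gieseker inequality for the parabolic structure of weight \(1/N\) defined by \(q\). Its error term does not involve the singularities of \(C\).

\begin{proposition}\label{prop:modification}
Let \(H\) be ample, let \(N\ge2\), and let \(\Theta\) be a real divisor. Assume that
\begin{equation}\label{eq:stability}
   \Bigl(c_1(Q)+\rk(Q)\,\Theta-\frac{\epsilon(Q)}{N}\,C\Bigr)\cdot H\ge0
\end{equation}
for every torsion-free Higgs quotient \(Q\) of \(U\), with equality for \(Q=U\). Then
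\[
   \ch_2^\Theta(U)\le\frac{\deg L+\Theta\cdot C}{N}+\frac{\kappa(C)}{2N^2}.
\]
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:split} and take an \(N\)-th root cover \(Y\). We keep the letter \(\Theta\) for its pull-back. There is a morphism of schemes \(R_j\to\sigma_j\to\widetilde C\) over \(S\). Pulling back \(q\) gives a surjection \(q_j:\pi^*U\to L_j\) onto a line bundle on \(R_j\). Define
\[
   G_0=\pi^*U,\qquad G_j=G_{j-1}\cap\ker q_j,\qquad G=G_e .
\]

\medskip
\noindent\emph{Step 1: \(G\) is a Higgs subsheaf.}
By \eqref{eq:tangent}, the pull-back of \((q\otimes1)\circ\theta\) to \(\sigma_j\) takes values in \(L\otimes\cO_{\sigma_j}\,dy\subset L\otimes\Omega^1_{S'}|_{\sigma_j}\). By \eqref{eq:dy}, the form \(dy\) vanishes in \(\Omega^1_Y|_{R_j}\). Thus \(q_j\otimes1\) kills the image of the pulled-back Higgs field for every \(j\). That field therefore maps all of \(\pi^*U\) into \(G\otimes\Omega^1_Y\).

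\medskip
\noindent\emph{Step 2: the Chern character.}
The image of \(G_{j-1}\) in \(L_j\) is \(\mathcal I L_j\) for an ideal \(\mathcal I\supset\cO_Y(-R_j)\). Write \(\mathcal I=\mathcal J(-Z)\), where \(0\le Z\le R_j\) and \(\mathcal J\) has finite colength \(l\). A component of \(R_j\) which dominates \(\sigma_j\) lies in no other \(R_i\), so it does not occur in \(Z\). Hence \(Z\) is contracted in \(S'\), and both \(L_j\) and \(\Theta\) have degree zero on it. Since
\[
   \ch\bigl(\mathcal I/\cO_Y(-R_j)\bigr)=(R_j-Z)+\bigl(\tfrac12Z^2-l-\tfrac12R_j^2\bigr),
\]
we obtain
\[
   \ch_2^\Theta(G_{j-1}/G_j)\le\deg L_j+\Theta\cdot R_j-\tfrac12R_j^2 .
\]
Let \(\overline G\) be \(G\) modulo torsion. Summing over \(j\) and using Lemmas~\ref{lem:torsion} and~\ref{lem:split} gives
\begin{equation}\label{eq:lower}
   \ch_2^\Theta(\overline G)\ge\ch_2^\Theta(G)\ge
   \deg\pi\left(\ch_2^\Theta(U)-\frac{\deg L+\Theta\cdot C}{N}-\frac{\kappa(C)}{2N^2}\right).
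\end{equation}

\medskip
\noindent\emph{Step 3: semistability.}
Put \(M=\pi^*H\). Saturated Higgs subsheaves of \(\overline G\) correspond to \(\theta\)-invariant subspaces of \(U\otimes\C(Y)\). Their \(M\)-degrees depend only on the stalks of \(\overline G\) at the generic points of curves not contracted by \(\pi\). Away from \(C\), such a stalk is \(U\otimes\cO\). Over \(C\), it is the kernel of the map
\[
   U\otimes\cO\longrightarrow\cO/(z)
\]
induced by \(q\), where \(z^N\) generates the pulled-back ideal of \(C\). This description is invariant under the Galois group of \(\C(Y)/\C(S)\). By uniqueness, the Harder--Narasimhan filtration of \(\overline G\) is therefore defined over \(\C(S)\).

Its last quotient \(Q_Y\) thus comes from a torsion-free Higgs quotient \(Q=U/F\). If \(\epsilon(Q)=0\), then \(F\otimes\cO\) surjects onto \(\cO/(z)\), and the stalk of \(Q_Y\) over \(C\) is \(Q\otimes\cO\). If \(\epsilon(Q)=1\), this stalk is the kernel of \(Q\otimes\cO\to\cO/(z)\). In both cases
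\[
   c_1(Q_Y)\cdot M=\deg\pi\,\Bigl(c_1(Q)-\frac{\epsilon(Q)}{N}C\Bigr)\cdot H .
\]
The same formula with \(Q=U\) computes the degree of \(\overline G\). By \eqref{eq:stability}, the slope of \(\overline G\) is \(-\Theta\cdot M\), and the slope of \(Q_Y\) is at least as large. Hence \(\overline G\) is semistable. Lemma~\ref{lem:BG} gives \(\ch_2^\Theta(\overline G)\le0\), and \eqref{eq:lower} completes the proof.
\end{proof}

\subsection{Curves invariant under a foliation}

\begin{proposition}\label{prop:invariant}
Let \(\cN\) be a line bundle on \(S\), and let \(\omega:\cN\to\Omega^1_S\) be a non-zero map with \(df\circ f^*\omega=0\). Let \(M\) be nef and big, and let \(N\ge2\) satisfy \((\cN+C/N)\cdot M>0\). Then
\[
   \cN^2+\frac{2\,\cN\cdot C}{N}\le\frac1{N^2}\left(\kappa(C)+\frac{C^2+\kappa(C)}{N-1}\right).
\]
\end{proposition}

\begin{proof}
On the surface \(S'\) of Lemma~\ref{lem:split} we have \(\sum_{i\ne j}\sigma_i\cdot\sigma_j=\delta(C^2+\kappa(C))\). If some point lies on \(s\ge N\) of the curves \(\sigma_j\), blow it up and replace the curves by their strict transforms. This lowers \(\sum_{i\neq j}\sigma_i\cdot\sigma_j\) by \(s(s-1)\) and \(\sum_j\sigma_j^2\) by \(s\). After finitely many steps every point lies on at most \(N-1\) of the curves, and
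\begin{equation}\label{eq:selfint}
   \Bigl(\sum_j\sigma_j\Bigr)^2\ge\sum_j\sigma_j^2\ge-\delta\left(\kappa(C)+\frac{C^2+\kappa(C)}{N-1}\right).
\end{equation}

Take an \(N\)-th root cover \(Y\) of this new configuration. The form \(\omega\) restricts to zero on the smooth curve \(\sigma_j=\{y=0\}\), so locally it lies in \(\cO\,dy+y\,\Omega^1\). By \eqref{eq:dy}, its pull-back vanishes along \((N-1)R_j\) for each \(j\). A prime divisor of \(Y\) lies in at most \(N-1\) of the \(R_j\). The pull-back therefore vanishes along \(\sum_jR_j\), and
\[
   \cN'=\pi^*\cN\otimes\cO_Y\Bigl(\sum_jR_j\Bigr)
\]
has a non-zero map to \(\Omega^1_Y\). By \ref{R:Bog}, it is not big. Since \(\cN'\cdot\pi^*M>0\), Riemann--Roch forces \((\cN')^2\le0\). Expanding the square and using \eqref{eq:selfint} gives the assertion.
\end{proof}

\section{Sequences of Curves}\label{sec:sequences}

\subsection{Conormal data and their limiting varieties}

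\begin{definition}\label{def:datum}
A \emph{conormal datum} consists of a surface \(S\), an ample divisor \(H\), a vector bundle \(E\) of rank \(n\), and a map \(\varphi:E\to\Omega^1_S\). We put \(K=c_1(E)\), and we require that \(K\cdot H>0\) and that the Higgs bundle \(E\oplus\cO_S\), with \(\theta(a,b)=(0,\varphi(a))\), be \(H\)-stable.

A \emph{\(\lambda\)-sequence} consists of integral curves \(C_i\), with normalizations \(f_i:\widetilde C_i\to S\), and line subbundles \(\nu_i\subset f_i^*E\) such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item \(\varphi(\nu_i)\ne0\) and \(df_i(\varphi(\nu_i))=0\);
\item \(H\cdot C_i\to\infty\), and \(K\cdot C_i\ge\eta\,H\cdot C_i\) for a fixed \(\eta>0\);
\item \(\deg\nu_i\ge\lambda\,K\cdot C_i\).
\end{enumerate}
\end{definition}

Fix a \(\lambda\)-sequence with \(\lambda>1/(n+1)\). Let \(p:P\to S\) be the bundle of lines in \(E\), and put \(\zeta=c_1(\cO_P(1))\), so that \(p_*\cO_P(j)=\Sym^jE^\vee\). We omit \(p^*\) in intersection products. The line \(\nu_i\) lifts \(C_i\) to a curve \(\Lambda_i\subset P\).

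Choose the smallest integer \(w\) such that, along some subsequence, \(\Lambda_i\) lies in an integral subvariety \(W_i\subset P\) of dimension \(w+1\) and of bounded degree. Pass to that subsequence. The \(W_i\) form a bounded family, so we may assume that they lie in one connected component of the Hilbert scheme. Let \([W]\) be their common class. The images \(p(W_i)\) have bounded degree and contain \(C_i\), so \(p(W_i)=S\) for large \(i\). Thus \(1\le w\le n\). By B\'ezout's theorem, the minimality of \(w\) implies the following.

\begin{enumerate}[label=\textup{(G)}]
\item\label{G} For every bound on the degree, there are only finitely many \(i\) such that some effective divisor on \(P\) within that bound contains \(\Lambda_i\) but not \(W_i\).
\end{enumerate}

For \(m\ge1\), consider the Higgs bundle
\[
   V_m=\bigoplus_{j=0}^m\Sym^jE^\vee .
\]
Its Higgs field is multiplication by \(\varphi\in H^0(E^\vee\otimes\Omega^1_S)\) on the summands with \(j<m\), and zero on the last one. After rescaling the summands by constants, this is the \(m\)-th symmetric power of the dual of \(E\oplus\cO_S\). By \ref{R:Simpson}, every torsion-free Higgs quotient \(Q\) of \(V_m\) satisfies
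\begin{equation}\label{eq:slope}
   c_1(Q)\cdot H\ge-\rk(Q)\,\frac{m}{n+1}\,K\cdot H .
\end{equation}

Let \(U_i^j\) be the image of \(\Sym^jE^\vee\) in \(p_*\cO_{W_i}(j)\), and put
\[
   U_{m,i}=\bigoplus_{j=0}^mU_i^j .
\]
This is a torsion-free Higgs quotient of \(V_m\). Since \(\Lambda_i\subset W_i\), evaluating the last summand on \(\nu_i\) defines a surjection
\[
   q_i:f_i^*U_{m,i}\longrightarrow\nu_i^{-m}.
\]
It satisfies \eqref{eq:tangent} by condition (a).

\begin{lemma}\label{lem:generic}
Fix \(m\) and a real number \(t\). For all large \(i\), no torsion-free Higgs quotient \(Q\ne U_{m,i}\) of \(U_{m,i}\) satisfies both \(\epsilon(Q)=1\) and \(c_1(Q)\cdot H\le t\).
\end{lemma}

\begin{proof}
Suppose that \(Q\) is such a quotient, and let \(F\) be the kernel of \(V_m\to Q\). By \ref{R:Groth}, there is an integer \(b\), independent of \(i\) and \(Q\), such that \(F(bH)\) and \(T_S(bH)\) are globally generated. Since \(Q\ne U_{m,i}\), some section \(g=(g_0,\dots,g_m)\) of \(F(bH)\) has a component \(g_j\) which does not vanish on \(W_i\).

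By (a), there is a section \(v\) of \(T_S(bH)\) such that the linear form \(\varphi(v)\in H^0(E^\vee(bH))\) does not vanish on \(\Lambda_i\). Apply the Higgs field \(m-j\) times in the direction \(v\). This produces a section of a twist of \(F\) whose last component is \(\varphi(v)^{m-j}g_j\). Because \(\epsilon(Q)=1\), this component vanishes on \(\Lambda_i\). Hence the divisor of \(g_j\), which has class \(j\zeta+bH\), contains \(\Lambda_i\) but not \(W_i\). By \ref{G}, this happens for only finitely many \(i\).
\end{proof}

\subsection{The limiting inequality}

\begin{proposition}\label{prop:limit}
With the notation above,
\begin{equation}\label{eq:limit}
   \left(\zeta^{w+1}+(w+2)\lambda\,\zeta^wK+\binom{w+2}{2}\lambda^2\,\zeta^{w-1}K^2\right)\cdot[W]\le0 .
\end{equation}
\end{proposition}

\begin{proof}
The \(W_i\) form a bounded family. Hence there is \(j_0\) such that, for \(j\ge j_0\) and all \(i\), one has \(U_i^j=p_*\cO_{W_i}(j)\) and the higher direct images vanish. For these \(j\), the numerical Chern character of \(U_i^j\) is independent of \(i\). For \(j<j_0\), the sheaves \(U_i^j\) form a bounded family, and the same is true after passing to a subsequence. Thus \(\ch(U_{m,i})\) depends only on \(m\). We denote it by \(\ch(U_m)\).

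Fix \(m\), and put
\[
   r=\rk U_m,\qquad t=\bigl(c_1(U_m)+rm\lambda K\bigr)\cdot H .
\]
Then \(t>0\), by \eqref{eq:slope} and \(\lambda>1/(n+1)\). Set \(N_i=\lceil H\cdot C_i/t\rceil\), and define \(\lambda_i\) by
\[
   \bigl(c_1(U_m)+rm\lambda_iK\bigr)\cdot H=\frac{H\cdot C_i}{N_i}.
\]
Then \(N_i\to\infty\), \(\lambda_i\le\lambda\), and \(\lambda_i\to\lambda\).

We apply Proposition~\ref{prop:modification} to \((U_{m,i},q_i)\), with \(N=N_i\) and \(\Theta=m\lambda_iK\). Take \(i\) so large that \(N_i\ge2\) and \(\lambda_i>1/(n+1)\). Equality holds in \eqref{eq:stability} for \(Q=U_{m,i}\) by the choice of \(\lambda_i\). If \(\epsilon(Q)=0\), then \eqref{eq:stability} follows from \eqref{eq:slope}. A quotient with \(\epsilon(Q)=1\) which violates \eqref{eq:stability} has \(c_1(Q)\cdot H\le t\), and Lemma~\ref{lem:generic} excludes it for large \(i\). Therefore
\[
   \ch_2^{m\lambda_iK}(U_m)\le\frac{m\,(\lambda_iK\cdot C_i-\deg\nu_i)}{N_i}+\frac{\kappa(C_i)}{2N_i^2}.
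\]
The first term on the right is non-positive by (b) and (c). The second tends to zero, since \(\kappa(C_i)=O(H\cdot C_i)\). Hence
\begin{equation}\label{eq:level-m}
   \ch_2^{m\lambda K}(U_m)\le0\qquad\text{for every }m\ge1.
\end{equation}

We now let \(m\to\infty\). For \(s=0,1,2\), Grothendieck--Riemann--Roch gives
\[
   \ch_s(U_i^j)=\frac{j^{\,w-1+s}}{(w-1+s)!}\,p_*\bigl(\zeta^{w-1+s}\cdot[W]\bigr)+\text{(terms of lower degree in \(j\))}
\]
for \(j\ge j_0\). Summing over \(j\le m\),
\[
   \ch_s(U_m)=\frac{m^{w+s}}{(w+s)!}\,p_*\bigl(\zeta^{w-1+s}\cdot[W]\bigr)+O(m^{w+s-1}).
\]
Thus \(\ch_2^{m\lambda K}(U_m)\) equals \(m^{w+2}/(w+2)!\) times the left-hand side of \eqref{eq:limit}, up to \(O(m^{w+1})\). The assertion follows from \eqref{eq:level-m}.
\end{proof}

For \(E=\Omega^1_S\) and \(W_i=P\), the case \(m=1\) of \eqref{eq:level-m} is the asymptotic form of Miyaoka's inequality. The improvement comes from taking \(m\) large.

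\subsection{Exclusion of webs}

\begin{proposition}\label{prop:web}
One has \(w\ge2\).
\end{proposition}

\begin{proof}
Suppose that \(w=1\), so that the \(W_i\) are possibly singular surfaces, generically finite over \(S\). Let \(T\) be a minimal closed subset of the Hilbert scheme which contains the point of \(W_i\) for infinitely many \(i\), and keep only those \(i\). Then \(T\) is irreducible, and each of its non-empty open subsets contains these points for all large \(i\).

Resolve the generic fibre and shrink \(T\). We obtain resolutions \(\widetilde W_i\to W_i\) which are fibres of one smooth projective family, with a relatively very ample divisor \(A\). Let \(M\) be the pull-back of \(H\), which is nef and big on each fibre. After shrinking \(T\) again, there is an integer \(b\) such that \(bM-K_{\widetilde W_i}-2A\) is linearly equivalent to an effective divisor for all \(i\). These divisors, and the loci where the resolutions are not isomorphisms, have bounded degree. For large \(i\), the curve \(\Lambda_i\) therefore has a strict transform \(C_i'\subset\widetilde W_i\) which lies in none of them.

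Put \(h_i=H\cdot C_i=M\cdot C_i'\). By the choice of \(b\) and the Hodge index theorem,
\[
   \kappa(C_i')\le bh_i,\qquad (C_i')^2\le h_i^2/M^2 .
\]
Let \(\cN\) be the pull-back of \(\cO_P(-1)\) to \(\widetilde W_i\). The numbers \(\cN^2\) and \(\cN\cdot M\) do not depend on \(i\), and
\[
   \cN\cdot C_i'=\deg\nu_i\ge\lambda\eta h_i .
\]
Composing \(\cO_P(-1)\subset p^*E\) with \(\varphi\) and with the pull-back of forms gives a map \(\omega:\cN\to\Omega^1_{\widetilde W_i}\). By (a), it is non-zero and restricts to zero on the normalization of \(C_i'\).

Fix \(t>\max\{0,-\cN\cdot M\}\), and apply Proposition~\ref{prop:invariant} on \(\widetilde W_i\) with \(N=\lceil h_i/t\rceil\). Letting \(i\to\infty\) gives
\[
   \cN^2+2\lambda\eta t\le0 .
\]
This is false for large \(t\).
\end{proof}

\section{Proofs of the Degree Bounds}

\subsection{Restriction to a surface}

\begin{lemma}\label{lem:restriction}
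Assume that \(K_X\) is ample, or that \(X\) is a surface of general type with \(K_X^2>0\). Let \(\lambda>0\), and suppose that \((1-\lambda)d(D)-k(D)\) is not bounded above on the set of prime divisors. Then there is a smooth surface \(S\subset X\) such that \(E=\Omega^1_X|_S\), with the restriction map \(\varphi:E\to\Omega^1_S\), forms a conormal datum which has a \(\lambda\)-sequence. Moreover \(K^2>0\) and \(c_2(E)=c(X)K^2\). If \(K_X\) is ample, then \(H=K\) and \(E\) is \(H\)-semistable.
\end{lemma}

\begin{proof}
Choose prime divisors \(D_i\) with \(0\le(1-\lambda)d(D_i)-k(D_i)\to\infty\).

Suppose first that \(K_X\) is ample. Let \(S\) be cut out by \(n-2\) very general members of \(|aK_X|\), with \(a\) as in \ref{R:stable}, and put \(H=K=K_X|_S\). Then \(E\) is semistable. Let \(F\) be a non-zero proper saturated Higgs subsheaf of \(E\oplus\cO_S\). If \(\theta\) vanishes on \(F\), then \(F\subset\cO_S(-aK)^{\oplus(n-2)}\oplus\cO_S\), so its slope is non-positive. Otherwise \(F=F_1\oplus\cO_S\), with \(F_1\subset E\) of some rank \(s<n\), and its slope is at most
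\[
   \frac{s}{n(s+1)}\,K^2<\frac{K^2}{n+1}.
\]
Thus \(E\oplus\cO_S\) is stable.

By Bertini's theorem, \(C_i=D_i\cap S\) is integral, and its normalization \(\widetilde C_i\) is the inverse image of \(S\) in a resolution \(\widetilde D_i\). Let \(\nu_i\) be the kernel of the generically surjective map
\[
   f_i^*E\longrightarrow\Omega^1_{\widetilde D_i}\big|_{\widetilde C_i}.
\]
Then \(df_i(\varphi(\nu_i))=0\). Also \(\varphi(\nu_i)\ne0\), because \(S\) is transverse to \(D_i\) at a general point of \(C_i\). We have \(K\cdot C_i=a^{n-2}d(D_i)\) and
\[
   \deg\nu_i\ge a^{n-2}\bigl(d(D_i)-k(D_i)\bigr)\ge\lambda\,K\cdot C_i .
\]
Adjunction for \(\widetilde C_i\subset\widetilde D_i\) gives \(k(D_i)\ge-2-(n-2)a\,d(D_i)\). Hence \(d(D_i)\to\infty\), and we have a \(\lambda\)-sequence.

Now let \(X\) be any surface of general type, and take \(S=X\). Let \(M\) be the pull-back of the canonical class of the minimal model. Exceptional curves do not affect \(M\)-slopes, so \(\Omega^1_X\) is \(M\)-semistable by \ref{R:stable}. The computation above shows that \(\Omega^1_X\oplus\cO_X\) is \(M\)-stable. By Lemma~\ref{lem:BG}(1), it is stable for some ample \(H\). Define \(C_i=D_i\) and \(\nu_i\) as before. Since \(k(D_i)\ge-2\), we have \(H\cdot C_i\to\infty\). Finally, \(K_X\) is big, so \(K_X\cdot C\ge\eta H\cdot C\) for some \(\eta>0\) and all but finitely many curves \(C\).
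\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}]
Put \(c=c(X)\), and suppose that the assertion fails for some \(\lambda>\lambda_n(c)\ge1/(n+1)\). Apply Section~\ref{sec:sequences} to the sequence given by Lemma~\ref{lem:restriction}. By Proposition~\ref{prop:web}, either \(w=n\), or \(n=3\) and \(w=2\). We use the formulas
\[
   p_*\zeta^{n-1}=1,\qquad p_*\zeta^n=-K,\qquad p_*\zeta^{n+1}=K^2-c_2(E)=(1-c)K^2 .
\]

If \(w=n\), then \(W_i=P\), and \eqref{eq:limit} becomes
\begin{equation}\label{eq:generic}
   \binom{n+2}{2}\lambda^2-(n+2)\lambda+1-c\le0 .
\end{equation}
For \(n=2\) this says \(6(\lambda-\frac13)^2\le c-\frac13\). For \(n=3\) it says \(10(\lambda-\frac14)^2\le c-\frac38\). Both contradict \(\lambda>\lambda_n(c)\).

If \(n=3\) and \(w=2\), then \(W_i\) is a divisor of class \(e\zeta+J\), where \(e\ge1\) and \(J\) is a divisor on \(S\). Its equation is a non-zero map \(\cO_S(-J)\to\Sym^eE^\vee\). Symmetric powers of a semistable bundle are semistable in characteristic zero, so \(J\cdot K\ge eK^2/3\). Inequality \eqref{eq:limit} reads
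\[
   e\,(6\lambda^2-4\lambda+1-c)\,K^2+(4\lambda-1)\,J\cdot K\le0 .
\]
Since \(\lambda>1/4\), it follows that \(6\lambda^2-\frac83\lambda+\frac23-c\le0\). Equivalently, \(6(\lambda-\frac29)^2\le c-\frac{10}{27}\), which again contradicts \(\lambda>\lambda_3(c)\).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:three} and~\ref{thm:two}]
For a threefold, \(24\chi(\omega_X)=K_X\cdot c_2(X)\). The hypotheses are therefore \(c(X)\le4/9\) for \(n=3\) and \(c(X)\le1/2\) for \(n=2\). In the latter case \(K_X^2>0\), since \(c_2(X)>0\). The functions \(\lambda_n\) are increasing, with
\[
   \lambda_3(4/9)=\tfrac13,\qquad\lambda_2(1/2)=\tfrac12 .
\]
Thus Proposition~\ref{prop:general} applies to every \(\lambda\in(1/n,1)\). Dividing by \(1-\lambda\) gives any coefficient larger than \(n/(n-1)\) in front of \(k(D)\).
\end{proof}

\subsection{Nef cotangent bundles}

\begin{proof}[Proof of Theorem~\ref{thm:nef}]
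Define \(\lambda\) by \(1/(1-\lambda)=n+1+\varepsilon\), so that \(\lambda>n/(n+1)\). If the theorem fails, Lemma~\ref{lem:restriction} gives a \(\lambda\)-sequence with \(E\) nef and \(H=K\).

Suppose that \(w=n\). Since \(E\) is nef, its Segre number \(K^2-c_2(E)\) is non-negative, so \(c(X)\le1\). Then \eqref{eq:generic} gives \(\lambda\le2/(n+1)\), a contradiction.

Suppose that \(w\le n-1\). The class \(\alpha=\zeta+K\) is nef, because \(E^\vee\otimes\det E=\bigwedge^{n-1}E\) is nef. In terms of \(\alpha\), the left-hand side of \eqref{eq:limit} is
\[
   \Bigl(\alpha^{w+1}+\bigl((w+2)\lambda-w-1\bigr)\alpha^wK+\gamma\,\alpha^{w-1}K^2\Bigr)\cdot[W],
\]
where
\[
   \gamma=\binom{w+2}{2}\lambda^2-w(w+2)\lambda+\binom{w+1}{2}.
\]
The first two terms are non-negative, since \(\lambda>n/(n+1)\ge(w+1)/(w+2)\). As a polynomial in \(\lambda\), the coefficient \(\gamma\) has discriminant \(-w(w+2)\), so \(\gamma>0\). Finally \(\alpha^{w-1}K^2\cdot[W]>0\), because \(W_i\) dominates \(S\). This contradicts \eqref{eq:limit}.
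\end{proof}

\subsection{Orthogonal Shimura varieties}

For \(n=2\), examples of the following kind appear in \cite{ACG}.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Over \(F=\mathbb Q(\sqrt2)\), consider the quadratic form
\[
   \psi=x_1^2+\dots+x_n^2-\sqrt2\,(y_1^2+y_2^2).
\]
It has signature \((n,2)\), and its Galois conjugate is definite. Let \(\mathcal D\) be a connected component of the open subset \(\psi(z,\bar z)<0\) of the quadric \(\{\psi=0\}\subset\PP^{n+1}\). Choose a torsion-free finite-index subgroup \(\Gamma\subset\mathrm{SO}(\psi,\mathbb Z[\sqrt2])\) which preserves \(\mathcal D\). It acts freely and cocompactly, and \(X=\Gamma\backslash\mathcal D\) is projective with ample canonical class. If \(\mathcal L\) is the line bundle on \(X\) induced by \(\cO(-1)\), then \(K_X\equiv n\mathcal L\). The quadric has total Chern class \((1+h)^{n+2}/(1+2h)\). Hirzebruch proportionality \cite{Hir} therefore gives \(c(X)=(n^2-n+2)/(2n^2)\).

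Let \(v\in F^{n+2}\) satisfy \(\psi(v)>0\). Then \(\mathcal D\cap v^\perp\) is the analogous domain of dimension \(n-1\). Its quotient by its stabilizer in \(\Gamma\) is a compact manifold with canonical class \((n-1)\mathcal L\), up to numerical equivalence. This manifold is the normalization of a prime divisor \(D_v\subset X\). Hence
\[
   k(D_v)=\frac{n-1}{n}\,d(D_v).
\]
The union of the \(D_v\) is dense in \(X\), so there are infinitely many of them.

Suppose that their degrees were bounded. As in the proof of Proposition~\ref{prop:web}, infinitely many of them would have resolutions in one smooth projective family over an irreducible base, on which \(d\) and \(k\) are constant. Restricting to a suitable smooth curve in the base gives a family \(\mathcal Y\) with a dominant, generically finite map to \(X\). Its ramification divisor \(K_{\mathcal Y}-K_X\) is effective. On a general fibre this gives \(k\ge d\), a contradiction.
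\end{proof}

\end{document}
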